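\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title{Effective bounds for sums of $S$-units for almost all $S$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the Subspace Theorem, a linear equation in $S$-units has finitely many non-degenerate solutions, and a sum of $S$-units cannot have much cancellation. It is a long-standing problem to make these statements effective. We do so over $\Q$, for any number of terms, for all but $O(X^{s-\delta})$ of the sets $S$ of $s$ primes up to $X$. For these sets, every non-degenerate solution of $c_1u_1+\cdots+c_nu_n=0$ has height at most $(\max|c_i|)^C$, where $C$ is computable and depends only on $n$ and $s$. The exceptional sets do not depend on the coefficients. We also prove an effective theorem, with no exceptions, for large primes lying in a short interval.
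\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a finite set of primes. An $S$-unit is a non-zero rational number whose numerator and denominator are composed of primes in $S$. A great many Diophantine problems lead to an equation
\begin{equation}\label{unit}
c_1u_1+\cdots+c_nu_n=0
\end{equation}
in $S$-units $u_i$, or to the question of how small its left side can be; see \cite{EG}. Evertse \cite{Ev84} and van der Poorten and Schlickewei \cite{PS} proved that \eqref{unit} has, up to scaling, finitely many solutions in which no proper subsum vanishes. They also proved that if no subsum vanishes, then
\begin{equation}\label{EPS}
|c_1u_1+\cdots+c_nu_n|\gg_{S,c,\epsilon}H(u)^{-\epsilon}\max_i|c_iu_i|,
\end{equation}
where $H(u)$ is the projective height. Both proofs use the Subspace Theorem. They give neither a bound for the solutions of \eqref{unit} nor a value for the constant in \eqref{EPS}, and finding these is a well-known open problem. A recent discussion is in \cite[\S 8]{CDRRZ}.

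For $n=3$, linear forms in logarithms bound the solutions of \eqref{unit} by a power of the height of the coefficients, with an exponent that grows with the primes in $S$; see \cite{Gy}. Vojta \cite{Voj} treated $n=4$, and Bajpai and Bennett \cite{BB} treated $n=5$, provided that at most three places are involved. Over $\Q$ this allows two primes. Shparlinski and Stewart \cite{SS} introduced the point of view of letting $S$ vary. Their results concern three terms, and start from bounds for the exponents supplied by linear forms in logarithms or by the $abc$-conjecture. With more terms, no such bound is available as a starting point.

In this paper, we solve the effectivity problem over $\Q$ for almost all $S$, with any given numbers of terms and of primes. Apart from being computable, the exponents that we obtain are independent of $S$, a feature that the bounds from linear forms in logarithms lack already for $n=3$.

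We first fix some terminology (see also $\S 2$). We write $|x|$ for the largest absolute value of a coordinate of a vector $x$, and $P_S$ for the largest prime in $S$. The coefficients $c_i$ are always non-zero integers. A sum is \emph{non-degenerate} if none of its non-empty proper subsums vanishes; the whole sum may or may not vanish. Our main result is the following.

\begin{thm}\label{main}
Let $n\ge2$, $s\ge1$ and $0<\epsilon\le1$. There are effectively computable $C,\delta>0$, depending only on $n,s,\epsilon$, such that all but $O(X^{s-\delta})$ of the sets $S$ of $s$ primes up to $X$ have the following property. For all coefficients $c_1,\dots,c_n$ and all $S$-units $u_1,\dots,u_n$ such that $\sum c_iu_i$ is non-degenerate and $H(u)>(P_S|c|)^C$, we have
$$|c_1u_1+\cdots+c_nu_n|\ge H(u)^{-\epsilon}\max_i|c_iu_i|.$$
The implied constant is effective and depends only on $n,s,\epsilon$.
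\end{thm}

The total number of sets $S$ is of order $(X/\log X)^s$, so the exceptions have density zero. A non-zero sum is trivially at least $(|c|H(u))^{-1}\max|c_iu_i|$ in absolute value. Hence, for the sets in Theorem \ref{main}, the constant in \eqref{EPS} can be taken to be $(P_S|c|)^{-C-1}$.

For the equation \eqref{unit} we can remove the dependence on $S$ altogether.

\begin{thm}\label{uniform}
Let $n\ge2$ and $s\ge1$. There are effectively computable $C,\delta>0$, depending only on $n,s$, such that for all but $O_{n,s}(X^{s-\delta})$ of the sets $S$ of $s$ primes up to $X$, and for all coefficients $c_1,\dots,c_n$, every non-degenerate solution of \eqref{unit} in $S$-units satisfies
$$H(u)\le|c|^C.$$
\end{thm}

We do not obtain an effective bound for every $S$. Moreover, the proofs count the exceptional sets, but give no procedure to decide whether a given set is one of them.

\subsection*{Relations with counting solvable equations}
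Let $a,b,c$ be positive integers with $a+b\ne c$. Shparlinski and Stewart \cite{SS} conjectured that $au+bv=cw$ is solvable in positive $S$-units for only $O((X/\log X)^{s-1})$ sets of $s$ primes up to $X$ not dividing $abc$. They deduced this from the $abc$-conjecture. Unconditionally, they proved it up to logarithms for solutions with $v\le u^\theta$, where $\theta<1$ is fixed. If $H(u)>1$ then $H(u)$ is at least the smallest prime in $S$. So Theorem \ref{uniform} gives a smaller power saving that needs no restriction on the solutions or on the number of terms.

\begin{cor}
For fixed $c_1,\dots,c_n$, equation \eqref{unit} has a non-degenerate solution with $H(u)>1$ for only $O(X^{s-\delta})$ sets of $s$ primes up to $X$. For example, for all but $O(X^{4-\delta})$ quadruples of distinct primes up to $X$, the equation
$$p_1^{e_1}+p_2^{e_2}=p_3^{e_3}+p_4^{e_4}$$
has no solution in positive integers $e_1,\dots,e_4$.
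\end{cor}

The identity $1+1+2+\cdots+2^{n-3}=2^{n-2}$ shows that for $n\ge3$ every set containing $2$ is an exception in Theorem \ref{uniform}. Our value of $\delta$ is very small, which leaves the following question.

\medskip
\noindent\textbf{Question:} Does Theorem \ref{uniform} hold for every $\delta<1$, with $C$ depending on $\delta$?

\subsection*{Primes in a short interval}
On the way to Theorem \ref{main} we treat an explicit class of sets $S$. For these we make effective a stronger form of the finiteness theorem, namely \cite[Theorem 1]{Ev84} over $\Q$.

\begin{thm}\label{short}
Let $n\ge2$, $t\ge1$ and $0<\epsilon\le1$. There are effectively computable $\gamma\in(0,1]$, $N_0$ and $C$, depending only on $n,t,\epsilon$, with the following property. Let $N\ge N_0$ be an integer and let $S$ consist of $t$ primes in $[N,N+N^\gamma]$. Then every non-degenerate solution of \eqref{unit} in positive integral $S$-units with $\gcd(u_1,\dots,u_n)=1$ satisfies
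$$\bigl(\max_i|c_iu_i|\bigr)^{1-\epsilon}\le N^C|c_1\cdots c_n|.$$
\end{thm}

The closest earlier results that we know are the three-term bounds of Beukers \cite{Beu} and Bennett \cite{Ben} for the fractional parts of $(1+1/N)^k$, which come from explicit Pad\'e approximants.

Theorem \ref{main} is proved by comparing counterexamples attached to different sets $S$. If there were too many exceptional sets, we could find a large grid of them, in which two primes move in short intervals and the others stay fixed. Theorem \ref{short} shows that few counterexamples in one row or column have comparable heights. We may therefore pass to a smaller grid on which all the heights are far apart. Now Schmidt's method applies, although $S$ is not fixed: it is enough that each prime is shared by many of the counterexamples.

\medskip
\noindent\textbf{Organization of the paper.} In $\S 2$, we collect the results that we quote. In $\S 3$, we construct small integer relations from polynomial ones and prove Theorem \ref{short}. In $\S 4$, we use it to treat sums of comparable height. In $\S 5$, we bound the number of widely separated heights when the primes are allowed to move. Theorems \ref{main} and \ref{uniform} are proved in $\S 6$.

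\section{Preliminaries}

This section fixes notation and states the tools from the geometry of numbers, Diophantine approximation and combinatorics that are used later. All constants in the paper are effectively computable.

For $x\in\Q^n$ and $I\subseteq[n]=\{1,\dots,n\}$, put $\sigma_I(x)=\sum_{i\in I}x_i$ and $\sigma(x)=\sigma_{[n]}(x)$. We denote the coordinatewise product by $\circ$, and we identify the sum $\sum c_iu_i$ with the vector $x=c\circ u$. It is \emph{normalized} if the $u_i$ are positive integers with greatest common divisor $1$, in which case $H(u)=|u|$. We can always normalize by scaling $u$ and moving signs into $c$. A \emph{relation} is a non-degenerate sum with $\sigma(x)=0$. For normalized $u$ we put
$$L(u)=\{z\in\Z^n:\ z_1u_1+\cdots+z_nu_n=0\}.$$
For a polynomial or a vector of polynomials $P$, we write $|P|$ for the largest absolute value of a coefficient.

\medskip
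\noindent 2.1. \textbf{Heights and geometry of numbers.}
The height $H(W)$ of a subspace $W\subseteq\Q^g$ is the projective height of its vector of Pl\"ucker coordinates. Suppose that $0<r=\dim W<g$. By Cramer's rule, $W$ is annihilated by a non-zero integer linear form whose coefficients are at most $H(W)$ in absolute value. If $y_1,\dots,y_r$ is a basis of $W$, then
\begin{equation}\label{PiW}
\Pi_W=\Bigl\{\xi\in{\textstyle\bigwedge^{g-r}}\Q^g:\ \xi\wedge y_1\wedge\cdots\wedge y_r=0\Bigr\}
\end{equation}
is a hyperplane. The coefficients of its equation are, up to sign, the Pl\"ucker coordinates of $W$. So $H(\Pi_W)=H(W)$.

We use Siegel's lemma in the following form, which follows from the theorem of Bombieri and Vaaler \cite{BV} and Hadamard's inequality.

\begin{thm}\label{BV}
The rational solution space of $b$ homogeneous linear equations in $a$ unknowns, with integer coefficients of absolute value at most $B\ge1$, has a basis of integer vectors $z_j$ with $\prod_j|z_j|\le(\sqrt a\,B)^b$. In particular, if $b\le a/2$ there is a non-zero integer solution with $|z|\le\sqrt a\,B$.
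\end{thm}

The next lemma is Evertse's version \cite{Ev96} of a lemma of Davenport. We include the short proof.

\begin{lem}\label{Dav}
Let $v_1,\dots,v_M$ be a basis of $\R^M$ with $|v_j|\le\mu_j$, where $\mu_1\le\cdots\le\mu_M$. There are vectors $v_j'\in v_j+\Z v_1+\cdots+\Z v_{j-1}$ and a numbering of the coordinates such that, for all $j$ and $l$, the $l$-th coordinate of $v_j'$ is $O_M(\min(\mu_j,\mu_l))$.
\end{lem}

\begin{proof}
We use induction on $M$. Let $U$ be the span of $v_1,\dots,v_{M-1}$, and take as last coordinate one with the largest coefficient, in absolute value, in an equation of $U$. On $U$, it is bounded by the sum of the absolute values of the others. Project to the first $M-1$ coordinates and apply the induction hypothesis. This gives $v_1',\dots,v_{M-1}'$, and the last coordinate of $v_j'$ is $O(\mu_j)$.

Choose an integer combination $w$ of these vectors such that the projection of $v_M'=v_M-w$ is a combination of their projections with coefficients in $[0,1)$. For $l<M$, the $l$-th coordinate of $v_M'$ is then $O(\mu_l)$. So the first $M-1$ coordinates of $w$ are $O(\mu_M)$. Since $w\in U$, so is the last coordinate of $w$, and hence that of $v_M'$.
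\end{proof}

\medskip
\noindent 2.2. \textbf{Roth's lemma for hyperplanes.}
Let $F$ be a polynomial in $R$ blocks of $M$ variables. For a multi-index $\mathbf i=(\mathbf i_1,\dots,\mathbf i_R)$, let $F_{\mathbf i}$ be the corresponding partial derivative divided by $\mathbf i!$, and let $o_\nu(\mathbf i)$ be its total order in the $\nu$-th block. The following result goes back to Schmidt \cite{Sch}. It is \cite[Proposition 12.1]{EF}, or \cite[Lemma 26]{Ev96}, with the explicit constants absorbed into $\omega$.

\begin{thm}\label{Roth}
Let $M,R\ge2$ and $0<\theta\le1$. There is an effective $\omega=\omega(M,R,\theta)\ge1$ with the following property. Let $F\neq0$ have integer coefficients and be homogeneous of degree $d_\nu\ge1$ in the $\nu$-th block. Let $\Pi_1,\dots,\Pi_R$ be hyperplanes of $\Q^M$, each with a given basis. Suppose that
$$d_\nu\ge\omega d_{\nu+1}\quad(\nu<R),\qquad d_\nu\log H(\Pi_\nu)\ge\omega(d_1+\log|F|)\quad(\nu\le R).$$
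Then $F_{\mathbf i}(\xi_1,\dots,\xi_R)\ne0$ for some $\mathbf i$ with $\sum_\nu o_\nu(\mathbf i)/d_\nu\le\theta R$ and some $\xi_\nu\in\Pi_\nu$ whose coordinates in the given bases are integers of absolute value at most $\omega$.
\end{thm}

\medskip
\noindent 2.3. \textbf{Two combinatorial inequalities.}
Hoeffding's inequality \cite{Hoe} states that if $Z$ is a sum of $R$ independent random variables with values in $[-B,B]$, then
\begin{equation}\label{Hoe}
\operatorname{Prob}(Z>\mathbb EZ+D)\le\exp\bigl(-D^2/(2RB^2)\bigr)\qquad(D>0).
\end{equation}
The theorem of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST} states that a bipartite graph with at most $W$ vertices on each side and no complete subgraph $K_{B,B}$ has $O_B(W^{2-1/B})$ edges.

\section{Construct Small Relations from Polynomial Syzygies}

In this section, we prove Theorem \ref{short} and deduce Corollary \ref{shortcor}, which is the form used later. We replace $N$ by a variable, and show that the successive minima of $L(u)$ follow the degrees of the resulting polynomial relations.

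Let $x=c\circ u$ be a normalized relation. Write the primes of $S$ as $p_\alpha=N+b_\alpha$, with $0\le b_\alpha\le N^\gamma$, and let $u_i=\prod_\alpha p_\alpha^{e_{i\alpha}}$. Put
$$f_i(T)=\prod_{\alpha=1}^t(T+b_\alpha)^{e_{i\alpha}},\qquad k_i=\Bigl\lceil\frac{\log|c_i|}{\log N}\Bigr\rceil,\qquad d=\max_i(k_i+\deg f_i),\qquad E=d-\sum_ik_i.$$
The $f_i$ have no common zero, and $f_i(N)=u_i$. We have
\begin{equation}\label{sizes}
|x|\ge N^{d-1},\qquad |x|/|c_1\cdots c_n|\le2^dN^{E+n}.
\end{equation}
So our task is to bound $E$, and we may assume $d\ge1$. In this section $L=L(u)$ carries the norm $\|z\|=\max_i|z_i|N^{-k_i}$. Note that $c\in L$ and $\|c\|\le1$.

\begin{defn}
For $D\in\Z$, a \emph{syzygy of degree at most $D$} is a vector $P\in\Q[T]^n$ with $\sum_iP_if_i=0$ and $\deg P_i\le k_i+D$ for all $i$.
\end{defn}

The $f_i$ define a surjection $\bigoplus_i\cO(k_i)\to\cO(d)$ on $\mathbb P^1_\Q$. Its kernel splits as $\bigoplus_{j=1}^{n-1}\cO(-d_j)$, where
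$$d_1\le\cdots\le d_{n-1},\qquad d_1+\cdots+d_{n-1}=E.$$
Thus there are syzygies $P^{(j)}$ of degree at most $d_j$ such that the syzygies of degree at most $D$ are exactly the sums $\sum g_jP^{(j)}$ with $\deg g_j\le D-d_j$. The vectors $P^{(j)}(N)$ are linearly independent. Since $d_j\ge-\max k_i\ge-d$ and $E\le d$, we have $|d_j|\le nd$.

The first lemma is a variant of the function field theorems of Voloch \cite{Vol} and of Brownawell and Masser \cite{BM}. Its last step is modelled on \cite[\S 15]{EF}.

\begin{lem}\label{split}
If $1\le r\le n-2$ and $d_{r+1}\ge d_r+t$, then there is a non-empty proper subset $I\subset[n]$ such that $\sum_{i\in I}P_i^{(j)}f_i=0$ for all $j\le r$.
\end{lem}

\begin{proof}
Let $\mathcal F$ be the $\Q(T)$-span of $P^{(1)},\dots,P^{(r)}$. It contains every syzygy of degree less than $d_{r+1}$. Put $A=\prod_\alpha(T+b_\alpha)$. If $P$ is a syzygy of degree at most $d_r$, then $(A(P_if_i)'/f_i)_i$ is a syzygy of degree at most $d_r+t-1$, so it lies in $\mathcal F$. Hence the subspace $f\circ\mathcal F$ of $\Q(T)^n$ is stable under differentiation. The derivative of a vector in its reduced echelon basis vanishes in all pivot positions, and so is zero. Therefore $f\circ\mathcal F$ has a basis in $\Q^n$.

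Since $r\le n-2$, there is $w\in\Q^n$ orthogonal to $f\circ\mathcal F$ whose coordinates are not all equal. For $j\le r$, the vector $w\circ P^{(j)}$ is a syzygy of degree at most $d_r$. So $\mathcal F$ is stable under coordinatewise multiplication by $w$, and hence by any polynomial in $w$. One such polynomial is the indicator vector of $I=\{i:w_i=w_1\}$. This set has the required property.
\end{proof}

We have no good bound for the coefficients of the $P^{(j)}$. The next lemma shows that their values at $N$ can nevertheless be recovered from short integer vectors. As in the method of Thue and Siegel, we differentiate in order to avoid a zero at $N$.

\begin{lem}\label{special}
Let $0<\beta\le1$. If $\gamma$ is small enough and $N$ is large enough in terms of $n,t,\beta$, then each $P^{(j)}(N)$ lies in the $\Q$-span of $\{z\in L:\|z\|\le N^{d_j+\beta d}\}$.
\end{lem}

\begin{proof}
Put $k=\lfloor\beta d/(t+2)\rfloor$, and let $Z$ be the $\Q$-vector space of syzygies of degree at most $D=d_j+k$. It is defined by $O_n(d)$ equations in $O_n(d)$ unknowns, with integer coefficients at most $(2N^\gamma)^d$. By Theorem \ref{BV}, it has a basis of integral syzygies $P$ with
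$$\sum\log|P|\ll_nd^2(1+\gamma\log N).$$
Since $k+1>\beta d/(t+2)$, all but at most $k$ members of this basis satisfy
\begin{equation}\label{smallP}
\log|P|\ll_{n,t,\beta}d(1+\gamma\log N).
\end{equation}
These span a subspace $Z'\subseteq Z$ of codimension at most $k$. The syzygies $gP^{(j)}$ with $\deg g\le k$ form a subspace of $Z$ of dimension $k+1$. So $gP^{(j)}\in Z'$ for some $g\ne0$. Let $a\le k$ be the order of vanishing of $g$ at $N$.

For $P\in Z$, define $\partial P\in\Q^n$ by letting $(\partial P)_i$ be the coefficient of $Y^a$ in
$$\frac{(P_if_i)(N+Y)}{u_i}=P_i(N+Y)\prod_\alpha\Bigl(1+\frac Y{p_\alpha}\Bigr)^{e_{i\alpha}}.$$
The map $\partial$ is linear, $\sum_i(\partial P)_iu_i=0$, and $\partial(gP^{(j)})$ is a non-zero multiple of $P^{(j)}(N)$. Hence $P^{(j)}(N)$ is in the span of the vectors $z=(p_1\cdots p_t)^a\partial P$, where $P$ runs over the basis elements satisfying \eqref{smallP}. These vectors have integer coordinates, so they lie in $L$. If $P_i\ne0$, then
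$$|z_i|\le(2N)^{tk}(k_i+D+1)\,|P|\,(N+1)^{k_i+D}\,2^d.$$
It follows that
$$\|z\|\le N^{d_j+(t+1)k}\exp\bigl(O_{n,t,\beta}(d(1+\gamma\log N))\bigr).$$
For small $\gamma$ and large $N$ the last factor is at most $N^{\beta d/(t+2)}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{short}]
Take $\beta=\epsilon/(2n^2(n+1))$ and assume $N\ge n!$. Let $\lambda_1\le\cdots\le\lambda_{n-1}$ be the successive minima of $L$. By Lemma \ref{special},
\begin{equation}\label{upper}
\lambda_j\le N^{d_j+\beta d}\qquad(1\le j\le n-1).
\end{equation}
The signed maximal minors of $n-1$ independent vectors of $L$ form a non-zero integer multiple of the primitive vector $u$. Take vectors attaining the minima, and the minor that omits an index $i$ with $k_i+\deg f_i=d$. We get
$$N^{d-k_i}\le u_i\le(n-1)!\,\lambda_1\cdots\lambda_{n-1}\prod_{l\ne i}N^{k_l},$$
so $\lambda_1\cdots\lambda_{n-1}\ge N^{E-1}$. Together with \eqref{upper}, this gives
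\begin{equation}\label{lower}
\lambda_j\ge N^{d_j-n\beta d-1}\qquad(1\le j\le n-1).
\end{equation}

We claim that $E\le n^2(t+1+(n+1)\beta d)$. Suppose not. Put $d_0^+=0$ and $d_j^+=\max(d_j,0)$. Since $d_{n-1}\ge E/n$, there is $r$ with $0\le r\le n-2$ and
$$d_{r+1}-d_r^+\ge E/n^2>t+1+(n+1)\beta d.$$
Let $U$ be the span of the vectors of $L$ of norm at most $N^{d_r^++\beta d}$. By \eqref{lower}, $\dim U\le r$. As $c\in U$, we have $r\ge1$. By Lemma \ref{special}, $U$ contains $P^{(1)}(N),\dots,P^{(r)}(N)$, so these vectors form a basis of $U$. Evaluating the identities of Lemma \ref{split} at $N$, we obtain $\sum_{i\in I}c_iu_i=0$. This contradicts non-degeneracy and proves the claim.

For $N^{\epsilon/2}\ge2$, the claim and \eqref{sizes} give
$$|x|/|c_1\cdots c_n|\le N^{\epsilon d+O_{n,t}(1)}\le|x|^\epsilon N^{O_{n,t}(1)}.\qedhere$$
\end{proof}

\begin{cor}\label{shortcor}
Let $l\ge2$, $t\ge1$ and $0<\tau\le1$. There are $\gamma,\eta_0\in(0,1]$ and $N_0,m_0$ with the following property. Let $N\ge N_0$, $m\ge m_0$, and let $p_1,\dots,p_t$ be distinct primes in $[N,N+N^\gamma]$. Let $x$ be a sum of at most $l$ terms
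$$x_i=c_i\prod_\alpha p_\alpha^{e_{i\alpha}},\qquad 0\le e_{i\alpha}\le m,\qquad|c_i|\le N^{\eta_0m}.$$
\begin{enumerate}
\item[(a)] If $x$ is a relation, then $|e_{i\alpha}-e_{j\alpha}|<\tau m$ for all $i,j,\alpha$.
\item[(b)] If $\sigma(x)\ne0$, then $|\sigma(x)|\ge N^{-\tau m}\min_i|x_i|$.
\end{enumerate}
\end{cor}

\begin{proof}
We apply Theorem \ref{short} with $\epsilon=\tau/(4t+2)$ and at most $l+1$ terms. Take $\eta_0=\tau/(4l)$, and take $m_0$ so large that $lN^C<N^{\tau m/4}$. Since $|x|\le N^{(2t+1)m}$, we have
\begin{equation}\label{loss}
l\,|x|^\epsilon N^C\prod_i|c_i|<N^{\tau m}.
\end{equation}
This remains true when we delete terms or normalize.

For (a), normalize $x$. The theorem and \eqref{loss} give $N^{|e_{i\alpha}-e_{j\alpha}|}\le|x|<N^{\tau m}$. For (b), delete vanishing subsums until none is left, and normalize. Appending the term $(-\sigma(x))\cdot1$ produces a relation whose largest term lies between $|x|$ and $l|x|$ in absolute value. The theorem and \eqref{loss} give $|x|\le N^{\tau m}|\sigma(x)|$, which implies (b).
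\end{proof}

\section{Sums of Comparable Height}

In this section, we consider sums that differ only in one prime and in their coefficients. Proposition \ref{line} shows that few of them can have much cancellation. The contribution of the other primes is arbitrary here, since it will be eliminated by taking a determinant.

\begin{defn}
Let $\Delta>1$ and $n\ge2$. A non-zero vector $x\in\Q^n$ is \emph{$\Delta$-tight} if
$$|\sigma(x)|\le\Delta^{-n-3}|x|,\qquad\text{and}\qquad|\sigma_I(x)|\ge\Delta^{-1}|x|\quad\text{for all }\emptyset\ne I\subsetneq[n].$$
\end{defn}

\begin{prop}\label{line}
Let $n\ge2$, $t=n^2$ and $0<\tau\le1$. There are $\gamma,\eta_1\in(0,1]$ and $N_1,m_1$ with the following property. Let $N\ge N_1$, $m\ge m_1$ and $\Delta\ge N^{\tau m}$. Let $p_1,\dots,p_t$ be distinct primes in $[N,N+N^\gamma]$, let $w_1,\dots,w_n\in\Q^*$, and let $e_1,\dots,e_n\in[0,m]$ be integers with $\max e_i-\min e_i\ge\tau m$. If $c_{\alpha i}$ are non-zero integers with $|c_{\alpha i}|\le N^{\eta_1m}$, then the vectors
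$$x_\alpha=(c_{\alpha1}w_1p_\alpha^{e_1},\dots,c_{\alpha n}w_np_\alpha^{e_n})\qquad(1\le\alpha\le t)$$
are not all $\Delta$-tight.
\end{prop}

\begin{proof}
Take the constants of Corollary \ref{shortcor} for $n!$ terms, $t$ primes and $\tau/n$ in place of $\tau$, and put $\eta_1=\eta_0/n$. Suppose that all the $x_\alpha$ are $\Delta$-tight. The matrix $G$ with rows $x_\alpha/|x_\alpha|$ then has entries of absolute value between $\Delta^{-1}$ and $1$. We write $G_{A,I}$ for its submatrix with rows $A$ and columns $I$. Choose a partition of $[n]$ into non-empty sets $I,J$ such that $e_i-e_j\ge\tau m/n$ for all $i\in I$ and $j\in J$.

We first choose a minor. As long as the rank of the columns in $J$ can be lowered by deleting at most $n$ rows, delete such rows. This happens at most $n-1$ times, so a non-empty set $\mathcal R$ of rows remains. Let $G_{A,I'}$ be a non-singular square submatrix of $G_{\mathcal R,I}$ of maximal size. Deleting $A$ does not lower the rank of $G_{\mathcal R,J}$. So $G_{\mathcal R,J}$ has a non-singular square submatrix $G_{B,J'}$ of maximal size with $A\cap B=\emptyset$. Put $G'=G_{A\cup B,\,I'\cup J'}$.

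The terms in the expansion of $\det G'$ are indexed by the bijections $\pi:A\cup B\to I'\cup J'$. Up to a common non-zero factor, they are
$$\pm\prod_\alpha c_{\alpha\pi(\alpha)}\prod_\alpha p_\alpha^{e_{\pi(\alpha)}},$$
so Corollary \ref{shortcor} applies to them. Suppose that $\det G'=0$, and partition the terms into minimal vanishing subsums. The terms with $\pi(A)=I'$ add up to $\pm\det G_{A,I'}\det G_{B,J'}\ne0$. So one of the subsums contains terms $\pi$ and $\pi'$ with $\pi(A)=I'\ne\pi'(A)$. For some $\alpha\in A$ we then have $\pi(\alpha)\in I$ and $\pi'(\alpha)\in J$, which contradicts Corollary \ref{shortcor}(a). Hence $\det G'\ne0$, and Corollary \ref{shortcor}(b) gives
$$|\det G'|\ge N^{-\tau m}\Delta^{-n}\ge\Delta^{-n-1}.$$

On the rows $\mathcal R$, the columns in $I'$ span those in $I$, and the columns in $J'$ span those in $J$. So there is a vector $y$, indexed by $I'\cup J'$, such that for $\alpha\in\mathcal R$
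$$\sum_{i\in I'}G_{\alpha i}y_i=\frac{\sigma_I(x_\alpha)}{|x_\alpha|},\qquad\sum_{i\in J'}G_{\alpha i}y_i=\frac{\sigma_J(x_\alpha)}{|x_\alpha|}.$$
Adding these, we get $|G'y|\le\Delta^{-n-3}$. Cramer's rule gives $|y|\le n!\,\Delta^{-2}$. The first equation now yields $\Delta^{-1}\le n\cdot n!\,\Delta^{-2}$, which is false if $m_1$ is large.
\end{proof}

\section{Bound for the Number of Separated Heights}

In this section, we treat relations whose heights are far apart. The main result is Proposition \ref{separated}. We follow Schmidt's proof of the Subspace Theorem \cite{Sch}, with one large deviation estimate at each place as in Faltings and W\"ustholz \cite{FW} and Evertse and Ferretti \cite{EF}. The difference is that the relations involve different primes, so we give the argument in full.

\begin{prop}\label{separated}
Let $n\ge2$, $s\ge1$ and $0<\epsilon\le1$. There are an integer $k_0$ and a number $\Lambda\ge4$ such that no sequence of $k_0^2$ normalized relations $x_\nu=c_\nu\circ u_\nu$, each with at most $n$ terms, satisfies all of the following.
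\begin{enumerate}
\item[(i)] The coordinates of each $u_\nu$ involve at most $s$ primes, and those of all the $u_\nu$ together involve at most $2k_0+s$ primes.
\item[(ii)] $\prod_i|c_{\nu i}|\le|x_\nu|^{1-\epsilon}$ for every $\nu$.
\item[(iii)] The numbers $h_\nu=\log|x_\nu|$ satisfy $h_1\ge\Lambda$ and $h_{\nu+1}\ge\Lambda h_\nu$.
\end{enumerate}
\end{prop}

\subsection{Attach a hyperplane to a relation}
Put $g=n-1$ and $V=\{y\in\Q^n:\sigma(y)=0\}$. We identify $V$ with $\Q^g$ by the first $g$ coordinates, and $\bigwedge^qV$ with $\Q^M$, where $M=\binom gq$. A vector $\xi\in\bigwedge^qV\subset\bigwedge^q\Q^n$ has a coordinate $\xi_K$ for every $K\subset[n]$ of size $q$. For a fixed $i\in[n]$, we call the $M$ forms $\xi_K$ with $i\notin K$, in any order, a \emph{coordinate system}. Any $g$ of the $n$ coordinates identify $V\cap\Z^n$ with $\Z^g$. So two coordinate systems differ by a matrix in $GL_M(\Z)$ with entries $O_n(1)$.

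\begin{lem}\label{hyperplane}
Let $x=c\circ u$ be a normalized relation with $n$ terms and $\prod|c_i|\le|x|^{1-\epsilon}$. Suppose that $h=\log|x|$ is large in terms of $n$ and $\epsilon$, and put $\kappa=\epsilon/(2n^2)$. Let $\Sigma$ consist of $\infty$ and the primes dividing $u_1\cdots u_n$.

Then there are $q$ with $1\le q<g$, a hyperplane $\Pi\subset\bigwedge^qV$ with a basis of integer vectors, and for each $v\in\Sigma$ a coordinate system $\ell_{v1},\dots,\ell_{vM}$ and real numbers $a_{v1},\dots,a_{vM}$, such that $|\ell_{vl}(\xi)|_v\le e^{a_{vl}}$ for every vector $\xi$ of the basis, and
$$\log H(\Pi)\ge\kappa h,\qquad|a_{vl}|\le2nh,\qquad\sum_{v\in\Sigma}\sum_{l=1}^Ma_{vl}\le-\kappa h.$$
\end{lem}

\begin{proof}
Give $L=L(u)$ the norm $\|z\|=\max|z_i/c_i|$. Choose $i_\infty$ with $|x_{i_\infty}|=|x|$, and let $\phi(z)=(z_i/c_i)_{i\ne i_\infty}$. On $L$ we have $\sum(z_i/c_i)x_i=0$, so $|\phi(z)|\le\|z\|\le n|\phi(z)|$. Omitting the coordinate $i_\infty$ maps $L$ onto a sublattice of $\Z^g$ of index $u_{i_\infty}$. Hence $\phi(L)$ has determinant
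$$\Theta=|x|/|c_1\cdots c_n|\in[e^{\epsilon h},e^h].$$
Let $z_1,\dots,z_g$ be independent vectors attaining the successive minima $\lambda_1\le\cdots\le\lambda_g$ of $L$. By Minkowski's second theorem, $\lambda_1\cdots\lambda_g\asymp_n\Theta$, so $\lambda_g\ge e^{\epsilon h/n}$. Also $e^{-h}\le\lambda_1\le\|c\|=1$. Therefore there is $r$ with $1\le r<g$ and
\begin{equation}\label{gap}
\lambda_{r+1}\ge e^{2\kappa h}\max(1,\lambda_r).
\end{equation}
Let $U$ be the $\Q$-span of $z_1,\dots,z_r$. It contains every vector of $L$ of norm less than $\lambda_{r+1}$, and in particular $c$. Put $y_j=u\circ z_j\in V$, $W=u\circ U$, $q=g-r$, and $\Pi=\Pi_W$ as in \eqref{PiW}.

\medskip
\noindent\textbf{The height of $\Pi$.}
By $\S 2.1$, there is a non-zero $w\in\Z^n$ orthogonal to $W$ with $w_n=0$ and $|w|\le H(W)$. For $j\le r$, we have $w\circ z_j\in L$ and $\|w\circ z_j\|\le H(W)\lambda_r$. Suppose that $H(W)<\lambda_{r+1}/\lambda_r$. Then $U$ is stable under coordinatewise multiplication by $w$. As in Lemma \ref{split}, it is stable under multiplication by the indicator vector of the non-empty proper set $I=\{i:w_i=0\}$. Applied to $c\in U$, this gives $\sigma_I(x)=0$, a contradiction. So $H(\Pi)=H(W)\ge e^{2\kappa h}$.

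\medskip
\noindent\textbf{The basis of $\Pi$.}
For $J\subset[g]$ of size $q$, let $y_J$, $z_J$ and $\phi(z)_J$ be the exterior products of the $y_j$, the $z_j$ and the $\phi(z_j)$ over $j\in J$. Then
\begin{equation}\label{plucker}
(y_J)_K=(z_J)_K\prod_{i\in K}u_i,\qquad\text{and}\qquad(y_J)_K=(\phi(z)_J)_K\prod_{i\in K}x_i\quad\text{if }i_\infty\notin K.
\end{equation}
List the products $\prod_{j\in J}\lambda_j$ as $\mu_1\le\cdots\le\mu_M$. The last one belongs to $J_0=\{r+1,\dots,g\}$, and $\mu_{M-1}=\mu_M\lambda_r/\lambda_{r+1}$. The $y_J$ with $J\ne J_0$ form a basis of $\Pi$. Apply Lemma \ref{Dav} to the vectors $\phi(z)_J$, whose norms are at most $q!\,\mu_1,\dots,q!\,\mu_M$. Perform the same triangular operations on the $y_J$. The first $M-1$ vectors obtained are our basis of $\Pi$.

For a prime $p\in\Sigma$, use the coordinate system that omits an index $i$ with $p\nmid u_i$, and attach to the form $\xi_K$ the number $\sum_{j\in K}\log|u_j|_p$. At $\infty$, use the system that omits $i_\infty$, in the order $K_1,\dots,K_M$ given by Lemma \ref{Dav}, and put
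$$a_{\infty l}=\sum_{i\in K_l}\log|x_i|+\log\mu_{\min(l,M-1)}+O_n(1).$$
By \eqref{plucker} and Lemma \ref{Dav}, the basis satisfies the required inequalities. Since $\lambda_j\ge e^{-h}$ and $\prod\lambda_j\ll e^h$, we have $|\log\mu_l|\le gh+O_n(1)$. So $|a_{vl}|\le2nh$.

Finally, each element of a set of size $g$ lies in $b=\binom{g-1}{q-1}$ of its subsets of size $q$. Hence
\begin{align*}
\sum_{v,l}a_{vl}&=-b\sum_i\log u_i+b\Bigl(\sum_i\log|x_i|-h\Bigr)+b\sum_j\log\lambda_j-\log\frac{\lambda_{r+1}}{\lambda_r}+O_n(1)\\
&=-\log\frac{\lambda_{r+1}}{\lambda_r}+O_n(1),
\end{align*}
because the first two terms add up to $-b\log\Theta$. By \eqref{gap}, this is at most $-\kappa h$.
\end{proof}

\subsection{Construct the auxiliary polynomial}

\begin{proof}[Proof of Proposition \ref{separated}]
Put $\kappa=\epsilon/(2n^2)$, $\beta=\kappa/2^n$ and $\theta=\beta/(16n(s+1))$. We will choose $k_0$ first and then $\Lambda$. Suppose that the relations exist, and apply Lemma \ref{hyperplane} to each. After passing to a subsequence, we have $R=\lceil k_0^2/n^2\rceil$ relations with the same number of terms and the same $q$. In particular they have the same $M$, and $2\le M\le2^n$.

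Denote their data by $\Pi_\nu$, $\Sigma_\nu$, $\ell_{\nu vl}$ and $a_{\nu vl}$. Let $\Sigma=\bigcup\Sigma_\nu$, and let $R_v$ be the number of $\nu$ with $v\in\Sigma_\nu$. By (i),
\begin{equation}\label{places}
\#\Sigma\le2k_0+s+1,\qquad\sum_{v\in\Sigma}R_v\le(s+1)R.
\end{equation}
For $v\in\Sigma\setminus\Sigma_\nu$, choose any coordinate system and put $a_{\nu vl}=0$. The inequalities for the basis of $\Pi_\nu$ still hold there, since the basis is integral.

Let $Q=h_R$ and $d_\nu=\lceil Q/h_\nu\rceil$. Then
$$Q\le d_\nu h_\nu\le2Q,\qquad d_\nu\ge(\Lambda/2)d_{\nu+1},\qquad d_1+\cdots+d_R\le4Q/\Lambda.$$
Consider the arrays $\mathbf j=(j_{\nu l})$ of non-negative integers with $\sum_lj_{\nu l}=d_\nu$ for every $\nu$. They index the monomials of multidegree $(d_1,\dots,d_R)$. Define
$$A_v(\mathbf j)=\sum_{\nu,l}j_{\nu l}a_{\nu vl}.$$
For uniformly random $\mathbf j$, each $j_{\nu l}$ has mean $d_\nu/M$. So the means $E_v$ of the $A_v$ satisfy
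\begin{equation}\label{means}
\sum_vE_v=\sum_\nu\frac{d_\nu}M\sum_{v,l}a_{\nu vl}\le-\beta RQ.
\end{equation}
The blocks of $\mathbf j$ are independent, so $A_v$ is a sum of $R_v$ independent variables bounded by $4nQ$ in absolute value. Put $D_v=nQ\sqrt{32R_v\log(2\#\Sigma)}$. By \eqref{Hoe}, the proportion of arrays with $A_v(\mathbf j)>E_v+D_v$ is at most $1/(2\#\Sigma)$. By \eqref{places} and the Cauchy--Schwarz inequality, $\sum_vD_v\ll_{n,s}Q\sqrt{Rk_0\log k_0}$. Since $R\ge k_0^2/n^2$, we can fix $k_0$ so that $R\ge2$ and
\begin{equation}\label{deviations}
\sum_vD_v\le\beta RQ/4.
\end{equation}

We look for an integer polynomial $F\ne0$ of multidegree $(d_1,\dots,d_R)$ such that, for every $v\in\Sigma$, its expansion in the forms $\ell_{\nu vl}$ contains only monomials with $A_v(\mathbf j)\le E_v+D_v$. This is a linear system with at most half as many equations as unknowns. The number of unknowns and the coefficients are at most $\exp(O_n(d_1+\cdots+d_R))$. So Theorem \ref{BV} gives a solution with $\log|F|\ll_nQ/\Lambda$.

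We have $d_\nu\log H(\Pi_\nu)\ge\kappa Q$. Hence Theorem \ref{Roth} applies when $\Lambda$ is large, and it gives a non-zero integer $\Phi=F_{\mathbf i}(\xi_1,\dots,\xi_R)$. To estimate $|\Phi|_v$, expand $F_{\mathbf i}$ in the forms $\ell_{\nu vl}$. The coefficients are integers, and the sum of their absolute values is at most $\exp(O_n(Q/\Lambda))$. Each monomial that occurs comes from a monomial in the expansion of $F$, by lowering the exponents in the $\nu$-th block by a total of $o_\nu(\mathbf i)$. Also $|\ell_{\nu vl}(\xi_\nu)|_v\le e^{a_{\nu vl}}$, with an extra factor $M\omega$ when $v=\infty$. Therefore
$$\log|\Phi|_v\le E_v+D_v+\sum_{\nu:\,v\in\Sigma_\nu}2nh_\nu\,o_\nu(\mathbf i),$$
with an extra term $O_{n,\omega}(Q/\Lambda)$ when $v=\infty$. Summed over $v$, the last sums contribute at most $4n(s+1)\theta RQ=\beta RQ/4$. As $\Phi$ is a non-zero integer and $\infty\in\Sigma$, we get from \eqref{means} and \eqref{deviations}
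$$0\le\sum_{v\in\Sigma}\log|\Phi|_v\le-\beta RQ/2+O_{n,\omega}(Q/\Lambda).$$
The number $\omega$ does not depend on $\Lambda$, so this is false for large $\Lambda$.
\end{proof}

\section{Proof of the Main Theorems}

\subsection{Proof of Theorem \ref{main}}
The two previous sections treat comparable heights and separated heights. We now combine them, and begin by choosing the constants. Put
$$\epsilon_k=\frac\epsilon4(2n+6)^{k-n}\quad(1\le k\le n),\qquad\rho=\frac{\epsilon_1}s,\qquad\tau=\frac\rho2.$$
Take $\gamma,\eta_1,N_1,m_1$ so that Proposition \ref{line} holds with this $\tau$ for every number of terms from $2$ to $n$. Choose $C$ so large that $\eta=s/C$ satisfies
\begin{equation}\label{eta}
\eta\le\min\Bigl(\frac{\epsilon_1}n,\ \frac{\eta_1}4,\ \frac1{2m_1}\Bigr).
\end{equation}
Take $k_0$ and $\Lambda$ from Proposition \ref{separated}, applied with $n+1$, $s$ and $\rho$. We may assume that $X$ is large in terms of all these constants.

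At most $sX^{s-1/2}$ sets contain a prime not exceeding $X^{1/2}$. Call a tuple $(p_1,\dots,p_s)$ of distinct primes in $(X^{1/2},X]$ \emph{bad} if the corresponding set does not have the property in Theorem \ref{main}. It remains to count the bad tuples.

For each bad tuple, fix a normalized counterexample $x=c\circ u$. Its \emph{scale} $m$ is the least power of $2$ that is at least every exponent of a prime in a coordinate of $u$. Then $X^{m/4}\le H(u)\le X^{sm}$. From $H(u)>(X^{1/2}|c|)^C$ and the failure of the inequality in the theorem, we get
\begin{equation}\label{start}
|c|\le X^{\eta m},\qquad m\ge\frac1{2\eta}\ge m_1,\qquad|\sigma(x)|\le X^{-\epsilon_nm}|x|.
\end{equation}

\begin{lem}\label{tight}
By deleting terms of $x$ and normalizing, we obtain a sum $x'=c'\circ u'$ with $k$ terms, $2\le k\le n$, which has the following properties for $\Delta=X^{2\epsilon_{k-1}m}$.
\begin{enumerate}
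\item[(a)] The vector $x'$ is $\Delta$-tight, and $\max(1,|\sigma(x')|)\le\Delta^{-n-3}|x'|$.
\item[(b)] At least two of the primes $p_j$ divide some coordinate of $u'$ to an exponent of at least $\rho m$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $J\subseteq[n]$ be a minimal non-empty set with
$$|\sigma_J(x)|\le X^{-\epsilon_{\#J}m}\max_{i\in J}|x_i|.$$
It exists by \eqref{start}, and $k=\#J\ge2$. Let $x'$ be the normalization of $(x_i)_{i\in J}$. Since $\epsilon_k=2(n+3)\epsilon_{k-1}$, we have $|\sigma(x')|\le\Delta^{-n-3}|x'|$.

Let $\emptyset\ne I\subsetneq J$. If $I$ contains the index of a largest term of $x'$, then $|\sigma_I(x')|\ge\Delta^{-1/2}|x'|$ by minimality. Otherwise this holds for $J\setminus I$, so that
$$|\sigma_I(x')|\ge(\Delta^{-1/2}-\Delta^{-n-3})|x'|\ge\Delta^{-1}|x'|.$$
Thus $x'$ is $\Delta$-tight. If the integer $\sigma(x')$ is not zero, (a) follows. If it is zero, then $J=[n]$ by non-degeneracy. In that case $|x'|\ge X^{m/4}\ge\Delta^{n+3}$, and (a) follows again.

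Suppose that (b) fails, so that all primes but one, say $p_1$, have exponents less than $\rho m$ in $u'$. Some $u_i'$ is not divisible by $p_1$. For this $i$ we have $|x_i'|\le X^{(\eta+s\rho)m}\le\Delta$. Tightness gives $|x'|\le\Delta^2$, which contradicts (a).
\end{proof}

Fix such a sum $x'$ for each bad tuple, and call the primes in (b) \emph{heavy}. If $s=1$ there are no bad tuples, so let $s\ge2$. Divide the integers in $(X^{1/2},X]$ into $O(X/W)$ \emph{windows}, each consisting of at most $W=\lfloor X^{\gamma/2}\rfloor$ consecutive integers. A window with first element $N$ lies in $[N,N+N^\gamma]$, and $N\le X\le N^2$.

\begin{lem}\label{few}
There is $K=K(n,s,\epsilon)$ with the following property. Fix an index $j$, the primes $p_l$ for $l\ne j$, a window, and a scale $m$. Then at most $K$ primes $p_j$ in the window give a bad tuple of scale $m$ in which $p_j$ is heavy.
\end{lem}

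\begin{proof}
Put $\zeta=\min(\tau,\eta_1/(4s))$ and $K=n^3\lceil1/\zeta\rceil^{ns}$. Divide $[0,m]$ into $\lceil1/\zeta\rceil$ intervals of length at most $\zeta m$. Suppose that there are more than $K$ such tuples. Then we can find $n^2$ of them which have the same $k$, and for which the exponent of the $l$-th prime in $u_i'$ lies in the same interval, for every $i$ and $l$. They have the same $\Delta$, and $\Delta\ge N^{\tau m}$.

Let $e_{il}$ be the least value of that exponent among the $n^2$ tuples, and put $w_i=\prod_{l\ne j}p_l^{e_{il}}$. For each of the tuples, we can write $x_i'=c_i''w_ip_j^{e_{ij}}$ with non-zero integers $c_i''$ satisfying
$$|c_i''|\le X^{(\eta+s\zeta)m}\le N^{\eta_1m}.$$
Since $u'$ is normalized and $p_j$ is heavy, $\min_ie_{ij}=0$ and $\max_ie_{ij}\ge(\rho-\zeta)m\ge\tau m$. Any $k^2$ of these tuples contradict Proposition \ref{line}.
\end{proof}

Now fix two indices $j<l$, the other $s-2$ primes, and a window for each of $p_j$ and $p_l$. Form the bipartite graph $\mathcal G$ on these two windows whose edges are the pairs $(p_j,p_l)$ giving a bad tuple in which both $p_j$ and $p_l$ are heavy.

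\begin{lem}\label{nogrid}
There is $B=B(n,s,\epsilon)$ such that $\mathcal G$ contains no $K_{B,B}$.
\end{lem}

\begin{proof}
Call two distinct edges \emph{close} if the ratio of the larger scale to the smaller is less than $\Lambda/\rho$. Scales are powers of $2$. So by Lemma \ref{few}, among the edges at any vertex, at most $K'=K(2\lceil\log_2(\Lambda/\rho)\rceil+1)$ are close to a given edge.

Suppose that $\mathcal G$ contains $K_{B,B}$ with $B=4K'k_0^4$. This subgraph has at most $2K'B^2$ close pairs of edges with a common vertex, and at most $K'B^3$ other close pairs. Choose $k_0$ vertices at random on each side. The expected number of close pairs on the chosen vertices is at most
$$2K'B^2(k_0/B)^3+K'B^3(k_0/B)^4<1.$$
Hence there is a subgraph $K_{k_0,k_0}$ with no close pair.

To each of its $k_0^2$ edges we attach a normalized relation. It is $x'$ if $\sigma(x')=0$. Otherwise it is $x'$ with the term $(-\sigma(x'))\cdot1$ appended. By Lemma \ref{tight}(a), this sum is non-degenerate and its largest term has absolute value $|x'|$. The relations involve at most $2k_0+s-2$ primes, so condition (i) of Proposition \ref{separated} holds. We also have
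\begin{equation}\label{range}
X^{2\epsilon_1m}\le\Delta\le|x'|\le X^{2sm}.
\end{equation}
By \eqref{eta}, \eqref{start}, \eqref{range} and Lemma \ref{tight}(a), the product of the absolute values of the coefficients is at most
$$X^{n\eta m}\Delta^{-n-3}|x'|\le\Delta^{-1}|x'|\le|x'|^{1-\rho}.$$
This is condition (ii). Finally, order the relations by their scales. Consecutive scales have ratio at least $\Lambda/\rho$, so \eqref{range} gives condition (iii) for large $X$. This contradicts Proposition \ref{separated}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{nogrid} and the theorem of K\H{o}v\'ari, S\'os and Tur\'an, each graph $\mathcal G$ has $O(W^{2-1/B})$ edges. There are $O(X^{s-2}(X/W)^2)$ such graphs. By Lemma \ref{tight}(b), every bad tuple is an edge of one of them. So the number of bad tuples is $O(X^sW^{-1/B})$, and the theorem follows with $\delta=\gamma/(2B)$.
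\end{proof}

\subsection{Proof of Theorem \ref{uniform}}
It remains to remove the factor $P_S$. This costs only a further set of exceptions lying on few hypersurfaces of bounded degree.

\begin{proof}[Proof of Theorem \ref{uniform}]
Let $C_0$ and $\delta\le1/2$ be the constants of Theorem \ref{main} for $\epsilon=1$, and put $C=(2n+1)C_0$. After discarding $O(X^{s-\delta})$ sets, we may assume that $S=\{p_1,\dots,p_s\}$ has the property in that theorem and lies in $(X^{1/2},X]$. Every relation $c\circ u$ then satisfies $H(u)\le(X|c|)^{C_0}$.

Suppose that some normalized relation has $H(u)>|c|^C$. Comparing the two bounds gives $|c|<X^{1/(2n)}$, and then $1<H(u)\le X^{2C_0}$. Writing $u_i=\prod_jp_j^{e_{ij}}$, we get $e_{ij}\le4C_0$. The point $(p_1,\dots,p_s)$ is a zero of
$$\sum_{i=1}^nc_iT_1^{e_{i1}}\cdots T_s^{e_{is}}.$$
Since $H(u)>1$, the monomials are not all equal. The terms with a given monomial therefore form a proper subsum, and by non-degeneracy they do not cancel. So the polynomial is not zero.

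There are $O_{n,s}(X^{1/2})$ possibilities for this polynomial. Each has degree $O_{n,s}(1)$, and hence $O_{n,s}(X^{s-1})$ integer zeros in $[1,X]^s$. This accounts for $O_{n,s}(X^{s-1/2})$ further sets $S$, and the theorem follows.
\end{proof}

\end{document}
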